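\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\a{\alpha}
\def\e{\epsilon}
\def\d{\delta}
\def\H{{\cal H}}
\def\bs{\setminus}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{rem}[equation]{Remark}
\begin{document}

\begin{center}\Large\textbf{On the sharp angle condition for the minimality of unions of two planes}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\centerline{\large\textbf{Abstract.}}
Morgan conjectured that the union of two planes in $\R^4$, with characteristic angles $\a_1\le\a_2$, is an Almgren minimal cone if and only if $\a_1+\a_2\ge120^\circ$. Lawlor showed that the condition is necessary, and Liang proved minimality for almost orthogonal planes. We prove the conjecture for all pairs with $\a_1\ge 40^\circ$. In particular, two planes whose angles are at least $60^\circ$ form a minimal cone, and $60^\circ$ cannot be lowered. The proof deforms a competitor by a map which depends on it, and which solves a Monge--Amp\`ere equation. By a different argument, we show that the corresponding optimal angle for planes of any dimension $d\ge3$ is $2\pi/(3d)$.

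\section{Introduction and preliminaries}

\subsection{Introduction}

This article is concerned with the exact angles at which a union of two planes stops being minimal.

A closed set is minimal in the sense of Almgren \cite{Al76} when no compactly supported Lipschitz deformation lowers its Hausdorff measure. A deformation may glue different sheets together, and the glued part is then counted only once, as in a soap film. Blow-up limits of minimal sets are minimal cones, and a 2-dimensional minimal set is locally bi-H\"older equivalent to such a cone \cite{DJT}. So the first question about singularities is to decide which cones are minimal.

In $\R^3$ the answer is the plane and the cones $\mathbb Y$ and $\mathbb T$ \cite{Ta}. The simplest new candidate in $\R^4$ is a union of two planes, which depends on two characteristic angles $\a_1\le\a_2\le\frac\pi2$. Morgan \cite{Mo93} conjectured that it is minimal exactly when $\a_1+\a_2\ge\frac{2\pi}3$, and Lawlor \cite{La94} proved that it is not minimal when $\a_1+\a_2<\frac{2\pi}3$ (see also \cite{2p}, Remark 1.4).

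In the other direction, orthogonal planes are minimal by a projection argument (cf.\ \cite{Mo84}). Liang \cite{2p} proved minimality when both angles exceed some $\theta<\frac\pi2$, and extended this in \cite{Li} to $m$ planes of dimension $d$, with an angle $\theta(m,d)$. These angles come from a compactness argument and are not explicit. We refer to the introduction of \cite{HLZ} for a recent account of the known minimal cones. To our knowledge, no pair of 2-planes on the critical line $\a_1+\a_2=\frac{2\pi}3$ was known to be minimal.

Define $\a_*\in(0,\frac\pi3)$ by
\be\label{astar}\sin^2\frac{\a_*}2=(2-\sqrt3)\sin^2\Big(\frac\pi3-\frac{\a_*}2\Big),\qquad\mbox{so that }\a_*\approx39.2^\circ .\ee
Our main result is the following.

\begin{thm}[Morgan's conjecture in $\R^4$ for $\a_1\ge\a_*$]\label{main}
Let two 2-dimensional planes have characteristic angles $\a_*\le\a_1\le\a_2\le\frac\pi2$. Their union is an Almgren minimal cone if and only if $\a_1+\a_2\ge\frac{2\pi}3$.
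\end{thm}

Along the critical line $\a_1$ runs from $30^\circ$ to $60^\circ$, so the theorem covers more than two thirds of it, including the symmetric point $(60^\circ,60^\circ)$. It does not prove the whole conjecture: the small triangle $\a_1<\a_*$, $\a_1+\a_2\ge\frac{2\pi}3$ remains open.

We also determine, for Almgren minimality, the best possible value of Liang's angle $\theta(2,d)$.

\begin{thm}[The optimal angle in every dimension]\label{alld}
Let $d\ge2$. If all the characteristic angles of two $d$-dimensional planes are at least $\frac{2\pi}{3d}$, then their union is an Almgren minimal cone. This is false for any smaller constant.
\end{thm}

In both theorems we prove a stronger, homological minimality (Definition \ref{mod2}), which passes to products with $\R^k$. We also show that minimality persists when the angles increase. For two transversal planes and Almgren minimality, this answers the question at the end of \cite{Li}.

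\medskip

Let us describe the proof of Theorem \ref{main}. A competitor contains two surfaces modulo 2, one for each plane. They share a part $C$, and the rest is a cycle $\Sigma$ modulo 2. The projection of $\Sigma$ to the bisecting plane may miss a set $K$, which we call a hole, and $C$ must cover this hole. When $\a_1=\a_2=\a$, we prove that $\Sigma$ saves at most $2|K|\cos\a$ in area, so $C$ pays for the saving when $\a\ge\frac\pi3$. To do this we construct a contraction of the bisecting plane, adapted to $K$, which turns $\Sigma$ into a cycle whose ends are two orthogonal planes.

When $\a_1\ne\a_2$, the same construction leads to a pair with two equal angles. We then apply it a second time, with another projection. A parity argument shows that the two holes are covered by disjoint parts of $C$.

Several ingredients come from elsewhere. Sums of cycles modulo 2 were used to control overlaps in \cite{YXY} and \cite{HLZ}. Our Monge--Amp\`ere equation is solved by the usual fixed point method for nonlinear Beltrami equations \cite{AIM}, and its Hessian is bounded by the injectivity argument of Faraco and Sz\'ekelyhidi \cite{FS}. The identity (\ref{Nj}) is a two-dimensional form of the calibration of Monge--Amp\`ere graphs in \cite{Wa}. Section 6 combines Steiner symmetrization with a rearrangement argument of P\'olya--Szeg\H o type.

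\medskip

The plan is as follows. Subsection 1.2 fixes the definitions. Section 2 contains some estimates for Jacobians, and the monotonicity in the angles. In Section 3 we construct the contraction, and in Section 4 we apply it to cycles. Theorem \ref{main} is proved in Section 5, and Theorem \ref{alld} in Section 6. Section 7 gives a corollary and lists what is left open.

\subsection{Preliminaries}

$\H^d$ is the $d$-dimensional Hausdorff measure, $|K|$ is the Lebesgue measure of $K$, and $\omega_d$ is the measure of the unit ball of $\R^d$.

$\|X\|$ is the operator norm of a matrix, and $J_Vf$ is the $d$-dimensional Jacobian of a map $f$ along a $d$-plane $V$.

Points of $\R^{2d}$ are written $(x,y)\in\R^d\times\R^d$, and $\Pi(x,y)=x$.

For a nonzero $\a\in[0,\pi)^d$, set
\be P_\pm(\a)=\{(x,y):\ y_i=\pm x_i\tan\tfrac{\a_i}2\mbox{ for all }i\},\qquad P(\a)=P_+(\a)\cup P_-(\a).\ee
Two distinct linear $d$-planes with characteristic angles $\a_1\le\dots\le\a_d\le\frac\pi2$ are congruent to $P_\pm(\a)$. If $\a_i>0$, exchanging $x_i$ and $y_i$ replaces $\a_i$ by $\pi-\a_i$. When a set $F$ coincides with $P=P(\a)$ outside a bounded set, its excess is
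\be e(F)=\H^d(F\bs P)-\H^d(P\bs F).\ee
The cone $P$ is Almgren minimal if $e(\varphi(P))\ge0$ for every Lipschitz map $\varphi$ which is the identity outside a ball.

We use rectifiable flat chains modulo 2 (\cite{Fe}, 4.2.26 and 4.3; \cite{Fl}). Such a chain is identified with a rectifiable Borel set, up to $\H^d$-null sets. Addition is the symmetric difference $\triangle$, and mass is $\H^d$. The image $f_\sharp Z$ under a Lipschitz map is the set of points with an odd number of preimages in $Z$. A compactly supported $d$-cycle in $\R^d$ vanishes. Hence, if $Z$ is a compactly supported $d$-cycle and $L:\R^{2d}\to\R^d$ is Lipschitz,
\be\label{parity}\sharp\big(Z\cap L^{-1}(z)\big)\mbox{ is even for almost every }z\in\R^d.\ee

\begin{defn}[Minimality modulo 2]\label{mod2}
A competitor modulo 2 for $P(\a)$ is a set $F=A_+\cup A_-$, where $A_\pm=P_\pm(\a)\triangle Z_\pm$ and $Z_\pm$ are compactly supported rectifiable $d$-cycles modulo 2. We say that $P(\a)$ is minimal modulo 2 if $e(F)\ge0$ for all such $F$.
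\end{defn}

If $\varphi$ is a deformation as above, then $\varphi(P)$ contains the competitor $\varphi_\sharp P_+\cup\varphi_\sharp P_-$. So minimality modulo 2 implies Almgren minimality. By orthogonal projection, it does not depend on the ambient dimension.

\section{Some estimates for Jacobians, and monotonicity in the angles}

\begin{pro}\label{mono}
Let $\a\ne0$ and $0\le\a_i\le\a_i'\le\frac\pi2$ for all $i$. If $P(\a)$ is minimal modulo 2, then so is $P(\a')$. When all the $\a_i$ are positive, the same holds for Almgren minimality.
\end{pro}

\begin{proof}
We may assume that only one angle changes. Set $\beta=\a_i/2<\beta'=\a_i'/2$. Let $\Lambda_1$ and $\Lambda_2$ be the linear maps which multiply $(x_i,y_i)$ by
$$\Big(\frac{\cos\beta}{\cos\beta'},\frac{\sin\beta}{\sin\beta'}\Big)\quad\mbox{and}\quad\Big(\frac{\sin\beta}{\cos\beta'},\frac{\cos\beta}{\sin\beta'}\Big)$$
respectively, and fix the other coordinates. Each $\Lambda_k$ is an isometry on each plane $P_\pm(\a')$, and maps $P(\a')$ onto a cone congruent to $P(\a)$.

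Write $\Lambda_k^T\Lambda_k=I+R_k$. Since $R_k$ has rank at most 2, for every $d$-plane $V$ there are $r,r'\ge-1$ such that
$$J_V\Lambda_k=\sqrt{(1+r)(1+r')}\le1+\tfrac12(r+r')=1+\tfrac12\tr_VR_k .$$
Choose $t\in[0,1]$ with $t\cos^2\beta+(1-t)\sin^2\beta=\cos^2\beta'$. Then $tR_1+(1-t)R_2=0$, and therefore $tJ_V\Lambda_1+(1-t)J_V\Lambda_2\le1$. For any competitor $F$ of $P(\a')$, the area formula gives
$$e(F)\ge t\,e(\Lambda_1F)+(1-t)\,e(\Lambda_2F).$$
Each $\Lambda_kF$ contains a competitor modulo 2 for the cone $\Lambda_kP(\a')$, so $e(F)\ge0$. If $\beta>0$, then $\Lambda_k$ is invertible and conjugates deformations to deformations, which gives the last statement.
\end{proof}

From here to the end of Section 5 we take $d=2$. For a $2\times2$ matrix $X$ with $\|X\|\le1$, set
\be j(X)=\sqrt{\det(I-X^TX)}.\ee
By Minkowski's determinant inequality, $\sqrt{\det}$ is superadditive, hence concave and increasing, on nonnegative symmetric $2\times2$ matrices. In particular $j$ is concave.

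\begin{lem}\label{mink}
Let $g:\R^2\to\R^2$ be smooth, with $\|Dg\|\le1$, and set $\Phi(x,y)=(g(x),y)$. Then at every point and for every 2-plane $V$,
$$j(Dg)\,J_V\Pi+J_V\Phi\le1 .$$
\end{lem}

\begin{proof}
On $V$, the Euclidean form $|\xi|^2+|\eta|^2$ is the sum of the nonnegative forms $|\xi|^2-|Dg\,\xi|^2$ and $|Dg\,\xi|^2+|\eta|^2$. The square roots of their determinants are the two terms above.
\end{proof}

\section{A contraction adapted to a planar set}

We first solve a Monge--Amp\`ere equation with a measurable coefficient. The essential point is that the bound on the Hessian does not depend on this coefficient.

\begin{pro}\label{MA}
Let $\eta>0$, and let $\rho:\R^2\to[\eta,1]$ be measurable and equal to a constant $\rho_\infty$ outside a bounded set. Let $B$ be a symmetric matrix with $0<B<I$ and $\det(I-B)=\rho_\infty\det B$. Then there is a $C^{1,1}$ function $u$ on $\R^2$ such that $D^2u-B\in L^2\cap L^4$ and, almost everywhere,
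$$0\le D^2u\le I,\qquad\det(I-D^2u)=\rho\det D^2u .$$
\end{pro}

\begin{proof}
\textbf{Step 1: the equation in complex form.} A symmetric matrix acts on $\C=\R^2$ by $z\mapsto mz+b\bar z$, with $m\in\R$ and $b\in\C$. Its eigenvalues are $m\pm r$, where $r=|b|$. With $k=1-\rho$, the equation reads
\be\label{quad}km^2-2m+1-kr^2=0 .\ee
For $0\le r\le\frac12$, the root which satisfies $km<1$ is
$$M(\rho,r)=\frac{1-kr^2}{1+\sqrt{1-k+k^2r^2}} .$$
We have $M(\rho,\frac12)=\frac12$ for every $\rho$, and
$$|\partial_rM|=\frac{kr}{\sqrt{1-k+k^2r^2}}\le q:=(1+4\eta)^{-1/2}<1 .$$
Set $M(\rho,r)=\frac12$ for $r\ge\frac12$. Then $M$ is bounded, and $q$-Lipschitz in $r$. The coefficients $(m_\infty,b_\infty)$ of $B$ satisfy $|b_\infty|<\frac12$ and $m_\infty=M(\rho_\infty,|b_\infty|)$.

\textbf{Step 2: existence.} Let $\mathcal S$ be the Fourier multiplier with symbol $\xi/\bar\xi$. It is an isometry of $L^2$, and is bounded on $L^4$. The map
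$$\phi\mapsto M(\rho,|b_\infty+\mathcal S\phi|)-m_\infty$$
sends $0$ to a bounded function with bounded support, and is a $q$-contraction of $L^2(\R^2;\R)$. Its fixed point $\phi$ is bounded, so $\phi$ and $\mathcal S\phi$ lie in $L^2\cap L^4$.

The symmetric matrix field with coefficients $(\phi,\mathcal S\phi)$ has Fourier transform $2|\xi|^{-2}\hat\phi\,\xi\otimes\xi$, so it is a Hessian. Thus we get a function $u$ with $D^2u-B\in L^2\cap L^4$, whose Hessian has coefficients $(m,b)$ with $m=M(\rho,|b|)$. By Morrey's inequality,
\be\label{morrey}|\nabla u(z)-\nabla u(z')-B(z-z')|\le C|z-z'|^{1/2}\quad\mbox{for all }z,z'.\ee

\textbf{Step 3: the bound on the Hessian.} The orthogonal projections of rank one are the maps $E_\omega z=\frac12(z+\omega\bar z)$, $|\omega|=1$. Let $h$ be the complex conjugate of $\nabla u-E_\omega$. Then
$$|h_{\bar z}|=|m-\tfrac12|=|M(\rho,|b|)-M(\rho,\tfrac12)|\le q\,|b-\tfrac\omega2|=q\,|h_z| ,$$
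so $h$ is quasiregular. The same inequality holds for $(m_\infty,b_\infty)$, and $b_\infty\ne\frac\omega2$. By (\ref{morrey}), $h$ is therefore an orientation preserving linear isomorphism plus $O(|z|^{1/2})$ at infinity.

By the Stoilow factorization (\cite{AIM}, Section 5.5), $h$ is an entire function composed with an orientation preserving homeomorphism of $\C$. Since $h$ is proper and has degree one, this entire function is affine. So $h$ is injective.

Now let $z\ne z'$ and $v=\nabla u(z)-\nabla u(z')$. We have shown that $v\ne E_\omega(z-z')$ for every $\omega$. This means that $v$ is not on the circle with diameter $[0,z-z']$, that is,
$$v\cdot(z-z')-|v|^2\ne0 .$$
The left side is continuous on the connected set $\{(z,z'):z\ne z'\}$. It is positive when $|z-z'|$ is large, by (\ref{morrey}) and because $B-B^2>0$. Hence it is always positive. It follows that $\nabla u$ is 1-Lipschitz and that $0\le D^2u\le I$ almost everywhere. In particular $|b|\le\frac12$, so (\ref{quad}) holds.
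\end{proof}

Now fix $\beta_1,\beta_2>0$ with $\gamma=\beta_1+\beta_2<\frac\pi2$. Write $s=\sin\gamma$, $c=\cos\gamma$, and
\be\label{G}G=\diag\Big(\frac{\sin\beta_2}{\cos\beta_1},\frac{\sin\beta_1}{\cos\beta_2}\Big)=sI-c\diag(\tan\beta_1,\tan\beta_2).\ee
The two expressions show that $0<G<sI$ and $\det(sI-G)=c^2\det G$.

\begin{pro}\label{contr}
Let $K\subset\R^2$ be bounded and measurable, and let $0<\e<1-s$. There is a smooth diffeomorphism $g$ of $\R^2$ such that $g(x)=Gx$ outside a bounded set, $\|Dg\|\le s+\e$, and
$$\mathcal I(g):=\int_{\R^2}\big(j(Dg)1_{\R^2\bs K}+c\,1_K-j(G)\big)\,dx\ge-\e .$$
\end{pro}

\begin{proof}
For a $2\times2$ matrix $X$, set
$$N(X)=c+\frac{\det(sI-X)}c=\frac{1-s\tr X+\det X}c .$$
For $\|X\|\le1$ we have $j(X)^2=(1+\det X)^2-(\tr X)^2-(X_{12}-X_{21})^2$, and therefore
\be\label{Nj}c^2\big(N(X)^2-j(X)^2\big)=\big(\tr X-s(1+\det X)\big)^2+c^2(X_{12}-X_{21})^2 .\ee
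The equation $\det(sI-X)=c^2\det X$ is equivalent to $\tr X=s(1+\det X)$. So if $X$ is symmetric, $0\le X\le sI$, and $X$ satisfies this equation, then
\be\label{eqcase}j(X)=N(X)=c\,(1+\det X).\ee
This applies to $X=G$. Since $j(X)\ge1-\|X\|^2$, (\ref{Nj}) then gives
\be\label{quadr}N(X)-j(X)\le C\|X-G\|^2\quad\mbox{when }\|X\|\le s+\e .\ee

Let $\eta>0$ be small. Apply Proposition \ref{MA} with $B=G/s$, $\rho=\eta$ on $K$, and $\rho=c^2$ elsewhere. Set $g_0=s\nabla u$. Then $0\le Dg_0\le sI$, and almost everywhere
\be\label{two}N(Dg_0)=j(Dg_0)\ \mbox{ outside }K,\qquad N(Dg_0)\le c+\eta/c\ \mbox{ on }K.\ee

Next we cut off. Let $R$ be so large that $K\subset B(0,R)$. Let $0\le\chi\le1$ be smooth, equal to 1 on $B(0,R)$, supported in $B(0,2R)$, with $|\nabla\chi|\le2/R$. Set $w=g_0-Gx$, denote by $w_R$ its mean on the annulus $U_R=B(0,2R)\bs B(0,R)$, and let
$$g_R=Gx+\chi\,(w-w_R).$$
By (\ref{morrey}),
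\be\label{cut}Dg_R=(1-\chi)G+\chi Dg_0+O(R^{-1/2})\quad\mbox{uniformly}.\ee
By the Poincar\'e inequality, $\int_{U_R}\|Dg_R-G\|^2\le C\int_{U_R}\|Dw\|^2$, which tends to 0 as $R\to\infty$.

The function $N$ is affine in $(X,\det X)$, and $g_R-Gx$ is Lipschitz with compact support. Hence $\int(N(Dg_R)-N(G))=0$. Together with (\ref{eqcase}), (\ref{quadr}) and (\ref{two}), this yields
$$\mathcal I(g_R)=\int\big(j(Dg_R)1_{\R^2\bs K}+c1_K-N(Dg_R)\big)\ge-\frac{\eta|K|}c-o(1)\qquad(R\to\infty).$$

Finally let $\tilde g=(1-\d)g_R+\d Gx$. By the concavity of $j$, we have $\mathcal I(\tilde g)\ge(1-\d)\mathcal I(g_R)-\d|K|$. Choose $\eta$ and $\d$ small, and then $R$ large. Then $\mathcal I(\tilde g)>-\e$. By (\ref{cut}), $\|D\tilde g\|\le s+\e$ and the symmetric part of $D\tilde g$ is at least $\frac\d2G$.

Let $g$ be the convolution of $\tilde g$ with an even mollifier of small support. It keeps these three properties, the first one by dominated convergence, and it equals $Gx$ outside a bounded set. A smooth strongly monotone map of $\R^2$ is a diffeomorphism.
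\end{proof}

\section{The excess of a cycle and the size of its hole}

Let $\a\in(0,\pi)^2$. A \emph{cycle with ends $P(\a)$} is a set $\Sigma=P(\a)\triangle Z$, where $Z$ is a compactly supported rectifiable 2-cycle modulo 2. Its \emph{hole} is the bounded measurable set
$$K=\R^2\bs\Pi(\Sigma).$$
By (\ref{parity}), almost every point outside $K$ has at least two preimages in $\Sigma$.

\begin{pro}\label{step}
Let $\Sigma$ be a cycle with ends $P(2\beta_1,2\beta_2)$, where $\gamma=\beta_1+\beta_2<\frac\pi2$, and let $K$ be its hole. Take $g$ from Proposition \ref{contr}, and set $\Phi(x,y)=(g(x),y)$. Then $\Phi(\Sigma)$ is a cycle whose ends are the planes
\be\label{newends}P'_\pm=\{y_1=\pm\nu x_1,\ y_2=\pm\nu^{-1}x_2\},\qquad\nu=\frac{\sin\beta_1}{\sin\beta_2},\ee
and
$$e(\Sigma)\ge e(\Phi(\Sigma))-2|K|\cos\gamma-2\e .$$
\end{pro}

\begin{proof}
Write $s_i=\sin\beta_i$ and $c_i=\cos\beta_i$. By (\ref{G}), the map $(x,y)\mapsto(Gx,y)$ sends $P_\pm$ to $P'_\pm$. So $\Phi(P_\pm)$ is a graph which coincides with $P'_\pm$ outside a bounded set. This proves the first claim.

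Let $U$ be a large disc, such that $g=G$ outside $U$ and $\Sigma=P$ outside $W=U\times\R^2$. Then $\Phi(W)=GU\times\R^2$. We integrate Lemma \ref{mink} over $\Sigma\cap W$ and use the area formula:
\be\label{ineq}\H^2(\Sigma\cap W)\ge2\int_{U\bs K}j(Dg)\,dx+\H^2(\Phi(\Sigma)\cap\Phi(W)).\ee
For the planes we have, using (\ref{eqcase}) for the last formula,
$$\H^2(P\cap W)=\frac{2|U|}{c_1c_2},\qquad\H^2(P'\cap\Phi(W))=2|U|\,\frac{s_1^2+s_2^2}{c_1c_2},\qquad j(G)=\frac{c_1^2c_2^2-s_1^2s_2^2}{c_1c_2}.$$
Since $c_1^2c_2^2-s_1^2s_2^2=1-s_1^2-s_2^2$, it follows that
$$\H^2(P\cap W)=2|U|\,j(G)+\H^2(P'\cap\Phi(W)).$$
Subtract this from (\ref{ineq}). We get $e(\Sigma)\ge e(\Phi(\Sigma))+2\mathcal I(g)-2|K|\cos\gamma$.
\end{proof}

\begin{cor}\label{iso}
Let $0<\theta\le\frac\pi2$. A cycle $\Sigma$ with ends $P(\theta,\theta)$ and hole $K$ satisfies
$$e(\Sigma)\ge-2|K|\cos\theta .$$
\end{cor}

\begin{proof}
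Suppose first that $\theta=\frac\pi2$, so that the planes are orthogonal. Let $p_\pm$ be the orthogonal projections onto them, and let $D$ be a large ball centered at 0. Since $p_\pm(P_\mp)=\{0\}$, (\ref{parity}) shows that $p_\pm(\Sigma\cap D)$ contains almost all of $P_\pm\cap D$. Also $J_Vp_++J_Vp_-\le1$ for every $V$; up to a rotation this is Lemma \ref{mink} with $g=0$. So $e(\Sigma)\ge0$.

If $\theta<\frac\pi2$, apply Proposition \ref{step}. Here $\nu=1$, so the new ends are orthogonal and $e(\Phi(\Sigma))\ge0$. Then let $\e\to0$.
\end{proof}

We shall use holes in two different projections. The next lemma says that they lie over essentially disjoint parts of the $x_1$-axis. For $K\subset\R^2$, write $K_t=\{\lambda:(t,\lambda)\in K\}$.

\begin{lem}\label{disj}
Let $\Sigma$ be a cycle with ends $P(\a)$, $\a\in(0,\pi)^2$, and let $K$ be its hole. Let $K'$ be the complement of the image of $\Sigma$ under $(x,y)\mapsto(x_1,y_2)$. Then $|K_t|\,|K'_t|=0$ for almost every $t\in\R$.
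\end{lem}

\begin{proof}
For $\kappa\in\R$, consider the Lipschitz map
$$L_\kappa(x,y)=\big(x_1,\min(x_2,y_2+\kappa)\big).$$
On $P_+$, the coordinate $y_2$ is an increasing linear function of $x_2$, so $L_\kappa$ is a bijection from $P_+$ to $\R^2$. On $P_-$ it is a decreasing one, so almost every point has zero or two preimages in $P_-$. By (\ref{parity}), almost every point of $\R^2$ belongs to $L_\kappa(\Sigma)$.

But if $\lambda\in K_t$ and $\lambda-\kappa\in K'_t$, then $(t,\lambda)\notin L_\kappa(\Sigma)$. Hence
$$\iint1_{K_t}(\lambda)\,1_{K'_t}(\lambda-\kappa)\,d\lambda\,dt=0\quad\mbox{for every }\kappa .$$
Integrating in $\kappa$ gives $\int|K_t||K'_t|\,dt=0$.
\end{proof}

\section{Conclusion in $\R^4$}

We now prove Theorem \ref{main}. The condition is necessary by Lawlor's theorem \cite{La94}, stated in the introduction. We show that it implies minimality modulo 2.

By Proposition \ref{mono}, we may replace $\a_1$ by $\min(\a_1,\frac\pi3)$, and then $\a_2$ by $\frac{2\pi}3-\a_1$. So we assume that $\a_*\le\a_1\le\frac\pi3$ and $\a_1+\a_2=\frac{2\pi}3$. With $\beta_i=\a_i/2$, we have $\gamma=\frac\pi3$. By (\ref{astar}), the number $\nu=\sin\beta_1/\sin\beta_2$ satisfies $2-\sqrt3\le\nu^2\le1$. Equivalently,
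\be\label{nu}0\le\frac{1-\nu^2}{1+\nu^2}\le\frac1{\sqrt3}.\ee

Let $F=A_+\cup A_-$ be a competitor modulo 2. It is the disjoint union of
$$\Sigma=A_+\triangle A_-\qquad\mbox{and}\qquad C=A_+\cap A_- .$$
Here $\Sigma$ is a cycle with ends $P(\a)$, and $C$ is bounded, with finite measure. Thus
\be\label{split}e(F)=e(\Sigma)+\H^2(C).\ee

\textbf{Step 1: a lower bound for $e(\Sigma)$.} Let $K$ be the hole of $\Sigma$. Fix a small $\e>0$, and take $g=(g_1,g_2)$ and $\Phi$ as in Proposition \ref{step}. Then
$$\|Dg\|\le\tfrac{\sqrt3}2+\e,\qquad e(\Sigma)\ge e(\Phi(\Sigma))-|K|-2\e .$$
Set $L(x,y)=(g_1(x),y_2)$ and $K'=\R^2\bs L(\Sigma)$. If we exchange the coordinates $x_2$ and $y_2$, the ends (\ref{newends}) of $\Phi(\Sigma)$ become $P(\theta,\theta)$ with $\tan\frac\theta2=\nu$, and the hole becomes $K'$. By (\ref{nu}), $\cos\theta\le1/\sqrt3$. So Corollary \ref{iso} gives
\be\label{lower}e(\Sigma)\ge-|K|-\frac2{\sqrt3}|K'|-2\e .\ee

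\textbf{Step 2: $C$ pays for both holes.} Before the exchange of coordinates, the hole of $\Phi(\Sigma)$ is $g(K)$. Apply Lemma \ref{disj} to $\Phi(\Sigma)$. It gives a Borel set $S\subset\R$ such that, up to null sets,
$$g(K)\subset(\R\bs S)\times\R,\qquad K'\subset S\times\R .$$
Split $C$ into the disjoint sets $C_1=C\cap\{g_1(x)\notin S\}$ and $C_2=C\cap\{g_1(x)\in S\}$.

By (\ref{parity}), almost every $x\in K$ is the projection of a point of $A_+$. This point is not in $\Sigma$, so it is in $C$. Since $g$ is a diffeomorphism, $g_1(x)\notin S$ for almost every $x\in K$. Hence
\be\label{pay1}|K|\le|\Pi(C_1)|\le\H^2(C_1).\ee

Similarly, $(x,y)\mapsto(x_1,y_2)$ is a bijection from $P'_+$ to $\R^2$, and $\Phi(A_+)\triangle P'_+$ is a compactly supported cycle. So almost every point of $K'$ lies in $L(A_+)$, and therefore in $L(C_2)$. Since $J_VL\le|\nabla g_1|$ for every $V$,
\be\label{pay2}|K'|\le\big(\tfrac{\sqrt3}2+\e\big)\H^2(C_2).\ee

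Combining (\ref{split})--(\ref{pay2}), we obtain
$$e(F)\ge-\frac{2\e}{\sqrt3}\H^2(C)-2\e .$$
As $\e$ is arbitrary, $e(F)\ge0$. Theorem \ref{main} is proved.\qed

\section{Planes of higher dimension}

In this section we prove Theorem \ref{alld}.

We first check that the constant cannot be lowered. Let all the angles be equal to $\theta$, with $0<\theta<\frac{2\pi}{3d}$. The three points $0,e^{\pm id\theta/2}\in\C$ are joined by a Steiner tree of length less than 2. Let $\Gamma$ be its image under the principal $d$-th root. The set $\{z\xi:z\in\Gamma,\ \xi\in S^{d-1}\}\subset\C^d$ has measure
$$d\,\omega_d\int_\Gamma|z|^{d-1}|dz|<2\omega_d .$$
Let $z_\pm:[0,1]\to\Gamma$ be Lipschitz paths from $0$ to $e^{\pm i\theta/2}$. The map $te^{\pm i\theta/2}\xi\mapsto z_\pm(t)\xi$ extends to a Lipschitz map equal to the identity outside the unit ball. This deformation lowers the measure of the two planes.

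For the positive statement, the case $d=2$ is contained in Section 5. By Proposition \ref{mono}, it remains to show that $P=\{y=\pm\tau x\}$ is minimal modulo 2 when
$$d\ge3,\qquad\beta=\frac\pi{3d},\qquad\tau=\tan\beta .$$

\subsection{Pointwise inequalities}

For $t_1,\dots,t_N\ge0$ and $0\le\phi<\frac\pi2$ with $N\sin^2\phi\le1$, we claim that
\be\label{prod}\prod_{i=1}^N(1+t_i^2)\ge\frac1{\cos^{2N}\phi}\Big(1-N\sin^2\phi+\frac{\cos^2\phi}N\Big(\sum_{i=1}^Nt_i\Big)^2\Big).\ee
Indeed, set $f(p,q)=1-p+pq^2$. If $p,p'>0$ and $p+p'\le1$, then
$$f(p,q)f(p',q')-f\Big(p+p',\frac{pq+p'q'}{p+p'}\Big)=pp'\Big((q^2-1)(q'^2-1)+\frac{(q-q')^2}{p+p'}\Big)\ge pp'(qq'-1)^2 .$$
Apply this repeatedly to the factors $(1+t_i^2)\cos^2\phi=f(\sin^2\phi,t_i/\tan\phi)$. This gives (\ref{prod}) for $\phi>0$, and the case $\phi=0$ follows by continuity.

Let $n=d-1$. For $0\le\theta\le\beta$, set $\mu=\tan\theta$, $\psi=\frac\pi3-n\theta\ge\theta$, $p=n\sin^2\theta$, and
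\be\label{abc}a=\frac{\sin\psi}{\cos^n\theta},\qquad b=\frac{\sin\theta\cos\theta}{\cos\psi\cos^n\theta},\qquad c=\frac{\cos^2\psi-p}{\cos\psi\cos^n\theta},\qquad\dot b=\mu\frac{db}{d\mu}.\ee
We have $\frac d{d\theta}\log b=\cot\theta+(n-1)\tan\theta-n\tan\psi$. Since $n\tan\theta\tan\psi\le\tan(n\theta)\tan\psi<1$ and $\psi\ge\theta$, we get
\be\label{bdot}0\le\dot b\le b\cos2\theta .\ee
Also $n\beta^2<\frac14$, so $\cos^n\beta\ge\frac78$. Consequently
\be\label{num}p<\frac14,\qquad b\le b(\beta)=\frac{\sin\beta}{\cos^n\beta}\le\frac6{5d},\qquad\frac p{\cos^2\psi}\le nb^2\le\frac12 .\ee
Taking $N=d$ and $\sin^2\phi=1/d$ in (\ref{prod}) gives $\prod(1+t_i^2)\ge\frac9{4d}(\sum t_i)^2$. By (\ref{num}), and because $d\ge3$,
\be\label{csheet}2b\sum_{i=1}^dt_i\le\prod_{i=1}^d\sqrt{1+t_i^2}.\ee

\begin{lem}\label{coef}
For $0<\theta\le\beta$ and $\sigma\ge0$, there are $\tilde a,\tilde c\ge0$, continuous in $(\theta,\sigma)$, such that

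$1^\circ$ $\tilde c+\tilde at_1+b(t_2+\dots+t_d)\le\prod_{i=1}^d\sqrt{1+t_i^2}$ for all $t_i\ge0$;

$2^\circ$ $\tilde a+\sigma\tilde c\ge a+\sigma c$;

$3^\circ$ $\tilde a\ge b+\dot b\,(1-\mu\sigma)_+$.

\noindent Moreover $(\tilde a,\tilde c)=(a,c)$ when $\sigma\ge\cot\psi$.
\end{lem}

\begin{proof}
Set $A=\sqrt{1-p}/\cos^n\theta$, $\kappa=(1-p/\cos^2\psi)^{1/2}$ and $\sigma_0=\cot\psi\le1/\mu$. Define
$$\tilde a=A\sin\chi,\qquad\tilde c=A\kappa\cos\chi,\qquad\mbox{where }\cot\chi=\kappa\min(\sigma,\sigma_0),\quad0<\chi\le\tfrac\pi2 .$$
For $\sigma\ge\sigma_0$ these are the numbers $a,c$ of (\ref{abc}).

For $1^\circ$, let $t=(t_2+\dots+t_d)\cos\theta/\sqrt{n(1-p)}$. By the Cauchy--Schwarz inequality, used twice, the left side satisfies
$$A\big(\kappa\cos\chi+t_1\sin\chi+t\sqrt{1-\kappa^2}\big)\le A\sqrt{1+t_1^2}\sqrt{1+t^2}.$$
And $A\sqrt{1+t^2}\le\prod_{i\ge2}\sqrt{1+t_i^2}$ by (\ref{prod}), with $N=n$ and $\phi=\theta$.

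It is enough to prove $2^\circ$ and $3^\circ$ for $\sigma\le\sigma_0$. Then $2^\circ$ holds because our choice of $\chi$ maximizes $\sin\chi+\kappa\sigma\cos\chi$.

For $3^\circ$, set $k=\cos2\theta$. By (\ref{bdot}) it suffices to show that
$$h(\sigma):=b\,(1+k-k\mu\sigma)\sqrt{1+\kappa^2\sigma^2}\le A\quad\mbox{on }[0,\sigma_0].$$
The derivative $h'$ has the sign of the concave polynomial $-2k\mu\kappa^2\sigma^2+(1+k)\kappa^2\sigma-k\mu$. This polynomial is negative at $0$. At $1/\mu$ it equals $(2\kappa^2\sin^2\theta-k\mu^2)/\mu$, which is nonnegative because $\kappa^2\ge\frac12$. So the maximum of $h$ on $[0,\sigma_0]$ is attained at an endpoint.

By (\ref{num}), $h(0)\le2b\le\frac45<A$. The inequality $h(\sigma_0)\le A$ says that $k(1-\mu\cot\psi)\le\frac ab-1$, that is,
$$\frac{\cos2\theta\,\sin(\psi-\theta)}{\cos\theta\sin\psi}\le\frac{\cos(\psi+\theta)\sin(\psi-\theta)}{\sin\theta\cos\theta}.$$
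This holds because $\cos(\psi+\theta)\sin\psi-\cos2\theta\sin\theta=\cos(\psi+2\theta)\sin(\psi-\theta)\ge0$.
\end{proof}

Note that $1^\circ$ implies $\tilde a\le1$, and that $3^\circ$ implies $a\ge b$.

\subsection{Symmetrization of the fibers}

Let $F=A_+\cup A_-$ be a competitor modulo 2. We may assume that $A_\pm$ are polyhedral, and that $\Pi$ is injective on each of their $d$-faces. Indeed, over a large cube, $(A_+,A_-)$ is a chain with coefficients in $\Z_2\times\Z_2$ and with polyhedral boundary. If all nonzero coefficients have norm 1, its mass is the measure of the union. By polyhedral approximation \cite{Fl}, there is a polyhedral chain with the same boundary, whose mass exceeds it by as little as we wish. We then subdivide, and move the vertices off the boundary slightly into general position.

As before, set $\Sigma=A_+\triangle A_-$, $C=A_+\cap A_-$ and $K=\R^d\bs\Pi(\Sigma)$. Near almost every $x$, the set $F$ consists of finitely many affine graphs, with differentials $Y_k$. Set
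$$\mathcal A(x)=\sum_k\sqrt{\det(I+Y_k^TY_k)} .$$
By (\ref{parity}), $A_+$ and $A_-$ have an odd number of points over almost every $x$. So $\mathcal A\ge1$, and $\Sigma$ has at least two points over almost every $x\notin K$. We have to prove that, for large $R$,
\be\label{goal}\frac12\int_{B(0,R)}\mathcal A\ge\frac{\omega_dR^d}{\cos^d\beta}.\ee

Fix $i$, and list the coordinates $y_i$ of the points of $A_+$ over $x$ as $h_1\ge h_2\ge\cdots$. Let $v_i^+(x)=h_1-h_2+h_3-\cdots$. Define $v_i^-$ from $A_-$, and $2u_i$ from $\Sigma$, in the same way. Set
$$v=\tfrac12(v^+-v^-),\qquad r=(u_1^2+\dots+u_d^2)^{1/2}.$$
An alternating sum does not change when two equal terms are removed. In a triangulation of any of our three cycles, each $(d-1)$-face belongs to an even number of $d$-faces. Hence the piecewise affine functions $v_i^\pm$ and $u_i$ have no jumps, and $v$ and $r$ are Lipschitz.

Let $\chi_\pm(h)\in\{0,1\}$ be the parity of the number of points of $A_\pm$ over $x$ with $y_i>h$. Then $2v_i=\int(\chi_+-\chi_-)dh$ and $2u_i=\int|\chi_+-\chi_-|dh$. Thus
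\be|v|\le r,\qquad r=0\mbox{ a.e. on }K,\qquad v=\tau x\mbox{ and }r=\tau|x|\mbox{ for large }|x| .\ee

Let $\|Y\|_1$ be the sum of the singular values of $Y$, so that $\sum_i|Y_{ii}|\le\|Y\|_1$. A sheet of $\Sigma$ enters $v_i$ and $u_i$ with coefficient $\pm\frac12$. A sheet of $C$ enters $v_i$ with coefficient $0$ or $\pm1$, and does not enter $u_i$. So, almost everywhere,
$$\dv v\le\frac12\sum_\Sigma\|Y_k\|_1+\sum_C\|Y_k\|_1,\qquad|\nabla r|\le\frac12\sum_\Sigma\|Y_k\| .$$
We apply Lemma \ref{coef} $1^\circ$ to the singular values of the sheets of $\Sigma$, with $t_1$ the largest one, and (\ref{csheet}) to those of $C$. For almost every $x\notin K$, and all $\theta$ and $\sigma$, we get
\be\label{point}\tfrac12\mathcal A\ge\tilde c+b\dv v+(\tilde a-b)|\nabla r| .\ee

\subsection{Integration over level sets}

If $|K|=0$, take $\theta=\beta$ and $(\tilde a,\tilde c)=(a,c)$ in (\ref{point}). Then $a=b$ and $c+d\,b\,\tau=\cos^{-d}\beta$, so (\ref{goal}) follows from the divergence theorem.

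Suppose now that $|K|>0$. Fix a large $R$ and a small $\d>0$. Let $f=r+\e|x|$, where $\e>0$ is so small that $f<\d$ almost everywhere on $K$. Excluding countably many values of $\e$, we have $\nabla f\ne0$ almost everywhere. Let $T=(\tau+\e)R$, so that $\{f<T\}=B(0,R)$. For $\d\le t\le T$, define $\rho(t)>0$, $D(t)$, $S(t)$ and $S^*(t)$ by
$$\omega_d\rho^d=|\{f<t\}|,\qquad D=\int_{\{f<t\}}\dv v,\qquad S=\H^n(\{f=t\}),\qquad S^*=d\,\omega_d\rho^n .$$
By the coarea formula, $\rho$ and $D$ are absolutely continuous. For almost every $t$, we have $D\le tS$ because $|v|\le f$, and $S\ge S^*$ by the isoperimetric inequality.

On the level $\{f=t\}$ we use (\ref{point}) with $\sigma=\rho'(t)$ and
$$\tan\theta=\mu(t):=\min\Big(\tau,\ \max_{\d\le t'\le t}\frac{t'}{\rho(t')}\Big).$$
Since $|\nabla r|\ge|\nabla f|-\e$, the coarea formula gives
\be\label{E}\frac12\int_{\{\d\le f<T\}}\mathcal A+\e\,\omega_dR^d\ge E:=\int_\d^T\big(\tilde c\rho'S^*+bD'+(\tilde a-b)S\big)\,dt .\ee

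The function $\mu$ is nondecreasing and absolutely continuous. At almost every $t$, either $\mu'=0$, or $\mu=t/\rho$ and $t\mu'/\mu=1-\mu\rho'$. So (\ref{bdot}) and Lemma \ref{coef} $3^\circ$ give $0\le tb'\le\tilde a-b$. We integrate $bD'$ by parts, and then use $D\le tS$, $S\ge S^*$ and Lemma \ref{coef} $2^\circ$, in this order. This yields
\be\label{E2}\begin{split}E&\ge[bD]_\d^T+\int_\d^T\big(c\rho'+a-(tb)'\big)S^*\,dt\\&=[b(D-tS^*)]_\d^T+\int_\d^T\Big(a+\Big(c+\frac{nbt}\rho\Big)\rho'\Big)S^*\,dt .\end{split}\ee

To estimate the last integral, define
$$W(\rho,t)=\begin{cases}\mathrm{Re}\,\big(e^{-i\pi/3}(\rho+it)^d\big)&\mbox{if }0\le t\le\tau\rho,\\ c(\beta)\rho^d+d\,b(\beta)\,t\rho^n&\mbox{if }t\ge\tau\rho .\end{cases}$$
By (\ref{abc}), $c+nb\tan\theta=\cos\psi/\cos^n\theta$. So $W$ is $C^1$, with
$$\partial_tW=d\,\rho^na,\qquad\partial_\rho W=d\,\rho^n(c+nbt/\rho),$$
where $a,b,c$ are now taken at $\tan\theta=\min(\tau,t/\rho)$. Hence the last integrand in (\ref{E2}) equals $\omega_d\frac d{dt}W(\rho(t),t)$ on the closed set where $\mu=\min(\tau,t/\rho)$. This set contains $\d$ and $T$.

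On each complementary interval $\mu$ is constant, and $\rho\ge t/\mu$ with equality at both ends. There the integrand is
$$\omega_d\frac d{dt}\big(c\rho^d+d\,b\,t\rho^n\big)+(a-b)S^* .$$
Since $a\ge b$, its integral does not increase if we replace $\rho(t)$ by $t/\mu$. After this replacement, the integral is the increment of $\omega_dW$ between the two ends. Thus the last integral in (\ref{E2}) is at least
$$\omega_d\big(W(R,T)-W(\rho(\d),\d)\big)=\frac{\omega_dR^d}{\cos^d\beta}-\frac12\omega_d\rho(\d)^d+O(\e+\d),$$
where the constant depends only on $R$ and $d$.

The term $-\frac12\omega_d\rho(\d)^d$ is compensated by $\frac12\int_{\{f<\d\}}\mathcal A$, because $\mathcal A\ge1$. For the boundary terms in (\ref{E2}), we have $D(T)-TS^*(T)=O(\e)$. Also $\dv v=0$ almost everywhere on $\{r=0\}$, so
$$D(\d)-\d S^*(\d)\le\|\dv v\|_\infty\,|\{0<r<\d\}| ,$$
which tends to 0 with $\d$. Letting $\e\to0$ and then $\d\to0$ in (\ref{E}), we obtain (\ref{goal}). Theorem \ref{alld} is proved.\qed

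\section{A corollary and some open questions}

The results above also apply to planes which are not transversal.

\begin{cor}
Let two $d$-planes have characteristic angles $0\le\a_1\le\dots\le\a_d\le\frac\pi2$. Their union is minimal modulo 2, hence Almgren minimal, in each of the following cases:

$1^\circ$ $\a_{d-1}\ge\a_*$ and $\a_{d-1}+\a_d\ge\frac{2\pi}3$;

$2^\circ$ for some $2\le k\le d$, the $k$ largest angles are all at least $\frac{2\pi}{3k}$.
\end{cor}

\begin{proof}
Take $k=2$ in the first case. By Proposition \ref{mono}, we may assume that the $d-k$ smallest angles vanish. The union is then $P'\times\R^{d-k}$, where $P'\subset\R^{2k}$ is minimal modulo 2 by Sections 5 and 6. For almost every $t\in\R^{d-k}$, the slice at $t$ of a compactly supported rectifiable cycle modulo 2 is again such a cycle. So almost every slice of a competitor is a competitor for $P'$. We conclude by the coarea inequality.
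\end{proof}

\begin{rem}
Three questions are not settled here.

$1^\circ$ In $\R^4$, Morgan's conjecture remains open for $\frac\pi6\le\a_1<\a_*$. The restriction $\a_1\ge\a_*$ was used only in (\ref{nu}). At the end point $(\frac\pi6,\frac\pi2)$ of the critical line, the exchange of $x_2$ and $y_2$ is a symmetry of the cone. A proof there should presumably treat the two holes at the same time.

$2^\circ$ For $d\ge3$, our argument is sharp for equal angles. It does not decide whether $\sum_i\a_i\ge\frac{2\pi}3$ is sufficient in general.

$3^\circ$ The topological minimality of \cite{Li} is defined with integer coefficients. Our proofs rely on the cycle $A_+\triangle A_-$, which need not exist for the competitors allowed there. We do not know whether Theorem \ref{main} holds for that notion.
\end{rem}

\end{document}
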